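\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\LL}{\mathcal L}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ {\bf #1}\par}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Exact Controllability for a Schr\"odinger equation\\ in the presence of several convex obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Schr\"odinger equation in a box of $\R^n$, $n\geq2$, with finitely many strongly convex holes. Two holes are enough to trap rays, and the known controllability results then lose derivatives. Under Ikawa's conditions we prove exact controllability in arbitrary time and with no loss, with a control acting on the outer boundary or near it. The main estimate concerns dispersing billiards in any dimension: a semiclassical measure that does not charge grazing rays has entropy at least half the sum of its positive Lyapunov exponents. We also show that the outer boundary matters: any two strongly convex holes can be enclosed in a smooth strongly convex domain for which exact controllability fails.
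\end{abstract}

{\bf AMS} 35Q41, 93B05, 93B07, 81Q50, 37C83.

\section{Introduction}

Let $\Omega_0\subset\R^n$, $n\geq2$, be a bounded domain. Let $\Omega_1,\dots,\Omega_N$ be smooth strongly convex open sets (all principal curvatures are positive) whose closures are disjoint and contained in $\Omega_0$. We put
\[
\Omega=\Omega_0\setminus\bigcup_{k\geq1}\overline{\Omega}_k,\qquad \Gamma_0=\partial\Omega_0,\qquad \Gamma_1=\bigcup_{k\geq1}\partial\Omega_k,
\]
and consider the system
\begin{equation}\label{sys}
\begin{cases}
i\partial_ty+\Delta y+q_0y=0,&\text{in }\Omega\times(0,T),\\
y=0,&\text{on }\Gamma_1\times(0,T),\\
y=\mathbf 1_{\Gamma_*}f,&\text{on }\Gamma_0\times(0,T),\\
y(0)=y_0,&\text{in }\Omega.
\end{cases}
\end{equation}
Here $q_0\in L^\infty(\Omega;\R)$, $\Gamma_*$ is a relatively open subset of $\Gamma_0$, $f$ is the control, and solutions are defined by transposition.

\begin{definition}
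System \eqref{sys} is {\bf exactly controllable} at time $T$ if, given $y_0,y_T\in H^{-1}(\Omega)$, there is $f\in L^2(\Gamma_*\times(0,T))$ for which $y(T)=y_T$.
\end{definition}

The case of one hole is well understood. Multipliers give controllability from $\Gamma_0$ \cite{Ma}, and so does Lebeau's theorem \cite{Le}, according to which the geometric control condition of \cite{BLR} is sufficient in any time. Mercado and Morales \cite{MM} allowed a dynamic boundary condition on the hole, by means of a Carleman weight built from its Minkowski functional. These methods stop at $N=2$. The shortest segment between two holes is a ray that never reaches $\Gamma_0$, and no strictly convex weight can increase away from both of its ends.

Exact controllability without geometric control is known for rectangles and tori \cite{Ja,AM} and for the disk \cite{ALM}. It is also known on closed manifolds of negative curvature, when the uncontrolled set is thin \cite{AR} or the dimension is two \cite{Jin,DJN}. For several convex holes satisfying Ikawa's conditions \cite{Ik}, and any smooth $\Gamma_0$, Burq \cite{Bu} proved controllability with a loss of derivatives; see also the survey \cite{La}. Burq and Zworski \cite{BZ} derived this result from resolvent estimates for the exterior problem, which carry a logarithmic loss. The example of Colin de Verdi\`ere and Parisse \cite{CP} shows that no argument local to the trapped set can remove that loss. One has to follow the waves everywhere in $\Omega$ for a logarithmic time, hence through tangential contacts with the holes.

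We do this here, and we find that the answer depends on $\Gamma_0$. For a box there is no loss, in any dimension. For suitable smooth convex boundaries a loss is unavoidable.

The positive result rests on an entropy estimate. On closed Anosov manifolds, Anantharaman \cite{An} proved that semiclassical measures have positive entropy. Anantharaman and Nonnenmacher \cite{AN} conjectured that the entropy is at least half the sum of the positive Lyapunov exponents, and proved it in constant curvature. Rivi\`ere \cite{Ri} proved it on surfaces; see \cite{No} for a recent account. We prove the corresponding bound for dispersing billiards in all dimensions. We are not aware of an earlier entropy bound for semiclassical measures in the presence of diffraction.

\subsection{General setting}

Consider a family of smooth, bounded, strongly convex obstacles in $\R^n$ with disjoint closures. Assume that it is invariant under a lattice and finite modulo that lattice. Let $M$ be the complement of the closed obstacles in the quotient torus $\mathbb T^n$. No assumption is made on the horizon.

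We denote by $\Phi_t$ the billiard flow, acting on points $\rho=(x,\xi)$ with speed $|\xi|$. A ray tangent to an obstacle goes on in a straight line, so that the flow is continuous. We write $d(x)$, or $d(\rho)$, for the distance from $x$ to the obstacles. Let $\mathcal S$ be the set of points whose ray has a tangential contact at some time. Let $J_t(\rho)$ be the product of the singular values of $d\Phi_t(\rho)$ that are at least $1$. For $\rho\notin\mathcal S$ we set
\[
\lambda^+(\rho)=\liminf_{t\to+\infty}t^{-1}\log J_t(\rho),
\]
collision times being excluded. When Oseledets' theorem applies, this is the sum of the positive Lyapunov exponents. The Kolmogorov--Sinai entropy of $\Phi_1$ is denoted by $H_{KS}$.

For $0<h\ll1$ we use the wave packets and the anti-Wick quantization
\[
\phi_\rho(z)=(\pi h)^{-\frac n4}e^{\frac ih\xi\cdot(z-x)-\frac{|z-x|^2}{2h}},\qquad
\Op(g)u=\int g(\rho)\langle u,\phi_\rho\rangle\phi_\rho\,d_h\rho,\qquad d_h\rho=\frac{d\rho}{(2\pi h)^n}.
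\]
On $M$, the packets are periodized, the integral is over $\mathbb T^n\times\R^n$, and functions are extended by zero. Thus $\Op(1)=I$, $\|\Op(g)\|\leq\sup|g|$, and $\Op(g)\geq0$ if $g\geq0$.

\begin{definition}
A {\bf semiclassical measure} is a measure $\mu$ such that $\langle\Op(g)u_h,u_h\rangle\to\int g\,d\mu$ for all $g\in C_c^\infty$, along a sequence $h\to0$, where $u_h\in H^2(M)\cap H^1_0(M)$ and
\begin{equation}\label{quasi}
\|u_h\|_{L^2}=1,\qquad \|(h^2\Delta+1)u_h\|_{L^2}=o\big(h/\log(1/h)\big).
\end{equation}
\end{definition}

Every sequence satisfying \eqref{quasi} has a subsequence with such a limit. We use the following standard facts, which hold as soon as the error in \eqref{quasi} is $o(h)$; see \cite{GL,BL} and \cite[Section 2]{GLS}.
\begin{itemize}
\item[(a)] $\mu$ is a $\Phi_t$-invariant probability measure on $M\times S^{n-1}$. It gives no mass to the boundary, since there are no gliding rays.
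\item[(b)] If $u_h=0$ and $h\partial_\nu u_h\to0$ in $L^2$ on an open piece of hypersurface, then the rays crossing that piece transversally have measure zero.
\end{itemize}

When $\Omega_0=\prod_j(0,L_j)$ is a box, repeated reflection in the faces turns $\Omega$ into a billiard $M$ with lattice $\prod_j2L_j\mathbb Z$. A ray of $M$ is \emph{observed} by an open set $\omega\subset\Omega$ if it meets a reflected copy of $\omega$. It is observed by $\Gamma_*$ if it crosses one of the reflection hyperplanes transversally, at a relatively interior point of the union of the copies of $\Gamma_*$ in that hyperplane. Our hypothesis on the control region is the following.
\begin{itemize}
\item[{\bf(H)}] Every invariant probability measure $\mu$ carried by unobserved rays of speed one satisfies $\mu(\mathcal S)=0$ and $H_{KS}(\mu)<\frac12\int\lambda^+d\mu$.
\end{itemize}
Under the geometric control condition there is no such measure, and (H) holds trivially.

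\subsection{Main results}

We begin with the estimate from which controllability is derived.

\begin{theorem}\label{thm:entropy}
Let $n\geq2$. There is a constant $C_0$, depending only on $M$, such that every semiclassical measure satisfies
\begin{equation}\label{entropy}
H_{KS}(\mu)+C_0\,\mu(\mathcal S)\geq\frac12\int_{\mathcal S^c}\lambda^+\,d\mu.
\end{equation}
\end{theorem}

\begin{remark}
By Poincar\'e recurrence, $\mu(\mathcal S)=0$ unless some ray has infinitely many tangential contacts. For every $M$, the theorem prevents eigenfunctions from concentrating on a periodic ray that hits the obstacles and is never tangent to them.
\end{remark}

\begin{theorem}\label{thm:boundary}
Let $\Omega_0$ be a box and assume that $\Gamma_*$ satisfies {\rm(H)}. Then \eqref{sys} is exactly controllable at every time $T>0$.
\end{theorem}

For a control acting in an open set $\omega\subset\Omega$, the system is
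\begin{equation}\label{sysd}
i\partial_ty+\Delta y+q_0y=\mathbf 1_\omega f\ \text{ in }\Omega\times(0,T),\qquad y=0\ \text{ on }\partial\Omega\times(0,T).
\end{equation}

\begin{theorem}\label{thm:distributed}
Let $\Omega_0$ be a box and assume that $\omega$ satisfies {\rm(H)}. For every $T>0$, system \eqref{sysd} is exactly controllable in $L^2(\Omega)$, with controls in $L^2(\omega\times(0,T))$.
\end{theorem}

Let $K$ be the set of rays of speed one outside $\bigcup_{k\geq1}\Omega_k$ that stay bounded for all times. We take Ikawa's conditions in the following form (see \cite{Ik,NZ}). First, no $\overline\Omega_k$ meets the convex hull of two of the other closed holes. Second, the topological pressure $\sup_\mu\big(H_{KS}(\mu)-\frac12\int\lambda^+d\mu\big)$, taken over invariant probability measures on $K$, is negative.

\begin{corollary}\label{cor}
Let $\Omega_0$ be a box and assume Ikawa's conditions. The conclusions of Theorems \ref{thm:boundary} and \ref{thm:distributed} hold when $\Gamma_*=\Gamma_0$ and when $\omega$ is any neighborhood of $\Gamma_0$ in $\Omega$.
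\end{corollary}

\begin{remark}
Two holes always satisfy Ikawa's conditions. For $N$ holes, the second condition follows from the first when $1+2\kappa D>(N-1)^2$, where $\kappa$ is the least principal curvature and $D$ is the least distance between holes. Indeed, per reflection, the entropy is at most $\log(N-1)$ and the area of a diverging front is multiplied by at least $1+2\kappa D$.
\end{remark}

The last result shows that the box cannot be replaced by an arbitrary convex domain.

\begin{theorem}\label{thm:counter}
Let $N=2$, $q_0=0$, and let $\gamma$ be the shortest segment between $\Omega_1$ and $\Omega_2$. There is a smooth strongly convex $\Omega_0$ containing both holes such that, for every $T>0$, system \eqref{sys} with $\Gamma_*=\Gamma_0$ is not exactly controllable. Nor is \eqref{sysd} exactly controllable in $L^2(\Omega)$ for any $\omega$ with $\overline\omega\cap\gamma=\emptyset$.
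\end{theorem}

\begin{remark}
We do not know whether the term $C_0\mu(\mathcal S)$ in \eqref{entropy} is needed. The boundary condition on the holes is Dirichlet throughout; the dynamic condition of \cite{MM} is not covered.
\end{remark}

The proof of Theorem \ref{thm:entropy} has three parts.
\begin{enumerate}
\item We bound the propagator between two packets at the exact scale $\sqrt h$, uniformly up to grazing incidence. The tool is complex scaling up to the boundary, due to Sj\"ostrand and Zworski \cite{SZ} and Harg\'e and Lebeau \cite{HL}.
\item We sum over chains of packets, using the convexity of the action. This is a form of the classical monotonicity of dispersing billiards \cite{CM,BFK}. It gives an estimate for weighted propagators, of the kind obtained in \cite{An,NZ,Sc} on manifolds without boundary.
\item We interpolate in a complex weight. This replaces the entropic uncertainty principle of \cite{AN}, and resembles the treatment of matrix products in \cite{SBT}.
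\end{enumerate}

Section \ref{sec:packets} contains the estimates on wave packets. Theorem \ref{thm:entropy} is proved in Section \ref{sec:entropy}, the controllability results in Section \ref{sec:control}, and Theorem \ref{thm:counter} in Section \ref{sec:counter}.

\section{Propagation of wave packets}\label{sec:packets}

Let $U(t)=e^{ith\Delta/2}$ be the Dirichlet propagator. Rays and packets are lifted to $\R^n$, and $U(t)$ commutes with periodization. Fix $\tau>0$ such that a ball of radius $10\tau$ meets at most one closed obstacle. For $0<\eta<\tau$ we set
\[
\mathcal F_\eta=\{(x,\xi):\ d(x)\geq\eta,\ 3/4\leq|\xi|\leq3/2\}.
\]
In this section constants may depend on $\eta$. \emph{Negligible} means $O(h^\infty)$, and $\nu$ is the normal pointing out of the obstacles.

\subsection{The normal derivative of a reflected packet}

Let $\Theta$ be an obstacle, $\Gamma=\partial\Theta$, and let $\rho\in\mathcal F_\eta$ with $\operatorname{dist}(x,\Theta)\leq10\tau$. Put $\gamma(t)=x+t\xi$. The free solution with initial value $\phi_\rho$ is $\phi=e^{iS/h}a$, where
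\[
S=\xi\cdot(z-x)-\frac{t|\xi|^2}2,\qquad a=(\pi h)^{-\frac n4}(1+it)^{-\frac n2}\exp\Big(-\frac{(z-\gamma(t))^2}{2h(1+it)}\Big).
\]
Choose $\chi_0\in C_c^\infty(0,\infty)$ equal to one on $[\eta/4,T_1]$, where $T_1\geq2\tau$ is so large that $\operatorname{dist}(\gamma(t),\Theta)\geq1$ for $t\geq T_1$. Let $v$ solve $2ih\partial_tv+h^2\Delta v=0$ outside $\Theta$, with $v=\chi_0\phi$ on $\Gamma$ and $v=0$ for $t\leq0$. On $[0,2\tau]$, the function $u=\phi-v$ is the Dirichlet evolution of $\phi_\rho$ outside $\Theta$, up to a negligible error. For $y\in\Gamma$ we define
\begin{gather*}
b=e^{-iS/h}h\partial_\nu u,\qquad p=\xi\cdot\nu(y),\qquad \xi_T=\xi-p\nu,\\
w=(p^2+h^{1/2})^{1/2},\qquad m=h^{-1/2}(y-\gamma(t)).
\end{gather*}

For $1/2\leq|\xi|\leq2$ we have
\begin{equation}\label{flux}
\int_\R\int_\Gamma w\,h^{-n/2}\langle m\rangle^{-n-1}\,d\sigma dt\leq C.
\end{equation}
Indeed, $|p|$ is the Jacobian of $(t,y)\mapsto y-t\xi$, and this map is at most two-to-one. This handles the region $|p|\geq h^{1/4}$. Near $p=0$, strong convexity gives $dp(\xi_T)\geq c$, so the level sets of $p$ project along $\xi$ as uniformly embedded $(n-2)$-manifolds. Integrating in $t$, over a level set, and then over $|p|\leq h^{1/4}$ gives $Ch^{1/4}h^{-n/2}h^{1/2}h^{(n-2)/2}h^{1/4}=C$.

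Let $Y_j$ be finitely many smooth vector fields spanning the tangent bundle of $\Gamma$.

\begin{proposition}\label{prop:trace}
If $D$ is a product of at most $k$ of the operators $\sqrt h\,\partial_t$, $\sqrt h\,Y_j$, then
\[
\big\|w^{-1/2}\big(\langle m\rangle+h^{-1/4}p_+\big)^kDb\big\|_{L^2((0,2\tau)\times\Gamma)}\leq C_k,
\]
uniformly in $\rho$ and in small $h$.
\end{proposition}

\begin{proof}
\step{Step 1: Complex scaling.}
The transform $\hat v(E)=\int e^{itE/h}e^{-t}v\,dt$ is the $L^2$ solution of $(\Delta+\varkappa^2)\hat v=0$ with the transformed boundary values, where $\varkappa^2=2(E+ih)/h^2$ and $\operatorname{Im}\varkappa>0$. Let $\Psi$ be the Fourier multiplier in $t$ given by a smooth function of $E$, supported in $(1/8,2)$ and equal to one on $[1/4,3/2]$. The boundary values oscillate at $E=|\xi|^2/2$, and the solution operator is polynomially bounded in $\langle E\rangle/h$. Hence $(1-\Psi)e^{-t}v$ is negligible with all its derivatives.

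Let $y,q\in\Gamma$ and $z=y+\sigma\nu(y)$, with $\sigma\neq0$ and $0\leq\arg\sigma\leq\pi/6$. Then
\[
(z-q)^2=|y-q|^2+2\sigma\,\nu(y)\cdot(y-q)+\sigma^2.
\]
By convexity the three terms have their arguments in $[0,\pi/3]$. Green's representation formula therefore extends $\hat v$ holomorphically to these points. For fixed $h$ it bounds the extension by $C|\sigma|^{-n}$. The same holds, with the same exponent, for each derivative of $\hat v$, since that is again a decaying solution smooth up to $\Gamma$. Integrating in $\sigma$ shows that the extension is smooth up to $\sigma=0$.

Put $\zeta=e^{i\pi/6}$ and $\sigma=\zeta r$, with $0\leq r\leq1$. For $r\geq1/2$ and $1/8\leq E\leq2$ the Green function is $O(e^{-c/h})$. Thus
\[
V_1(t,y,r)=e^{-iS(t,y)/h}\,(\Psi e^{-t}v)(t,y+\zeta r\nu(y))
\]
is negligible for $r\geq1/2$. Writing $\Delta$ in normal coordinates, we get $\LL V_1=0$, where $\LL=e^{-iS/h}Le^{iS/h}$, $S=S(t,y)$, and
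\[
L=2ih\partial_t+\zeta^{-2}h^2\partial_r^2+h^2\operatorname{div}_\Gamma\mathbf G\nabla_\Gamma+hB,\qquad \mathbf G=(I+\zeta r\,d\nu)^{-2}.
\]
Since $d\nu>0$, we have $\operatorname{Re}\mathbf G\geq c$ and $-\operatorname{Im}\mathbf G\geq cr$. Explicitly,
\begin{equation}\label{L}
\LL=\zeta^{-2}h^2\partial_r^2+p^2+2ih(\partial_t+\xi_T\cdot\nabla_\Gamma)+h^2\operatorname{div}_\Gamma\mathbf G\nabla_\Gamma+rB_1+hB_2.
\end{equation}
Here $B$ and $B_2$ are first order operators in $hY_j$ and $h\partial_r$, and $B_1$ is a first order operator in $hY_j$. Their coefficients are uniformly smooth and independent of $t$.

\step{Step 2: Energy estimates.}
Norms are taken in $L^2(h^{-1}dt\,d\sigma\,dr)$. We call $V$ admissible if it is smooth, decays rapidly in $t$, vanishes at $r=0$ and near $r=1$, and if $\tilde V=e^{iS/h}V$ has its time spectrum in $1/8\leq E\leq2$. Set
\begin{align*}
\|V\|_e&=\|h\partial_rV\|+\|r^{1/2}V\|+h^{1/3}\big(\|V\|+\|h\nabla_\Gamma V\|\big),\\
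\|F\|_*&=\inf_{F=F_1+F_2}\big(\|rF_1/h\|+h^{-1/3}\|F_2\|\big).
\end{align*}
Let $V$ be admissible and $I=\int|\LL V||V|$. The following three bounds hold up to an error $CI+Ch\|(\tilde V,h\nabla\tilde V)\|^2$.
\begin{itemize}
\item $\operatorname{Im}\langle L\tilde V,\tilde V\rangle$ bounds $X^2:=\|h\partial_r\tilde V\|^2+\|r^{1/2}h\nabla_\Gamma\tilde V\|^2$ by the error alone.
\item $\operatorname{Re}\langle L\tilde V,\tilde V\rangle$ bounds $\|h\nabla\tilde V\|^2$ by $C\|\tilde V\|^2$, because $E\leq2$.
\item $\operatorname{Re}\langle L\tilde V,r\tilde V\rangle$ bounds $\|r^{1/2}\tilde V\|^2$ by $CX^2$, because $E\geq1/8$.
\end{itemize}
The one-dimensional inequality $h^{2/3}\|V\|^2\leq C(\|h\partial_rV\|^2+\|r^{1/2}V\|^2)$ lets us absorb the terms of order $h$. Hence $\|V\|_e^2\leq CI$. Hardy's inequality gives $I\leq C\|\LL V\|_*\|V\|_e$. We obtain the first of the two estimates
\begin{equation}\label{energy}
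\|V\|_e\leq C\|\LL V\|_*,\qquad \|pV\|\leq C\|\LL V\|_*+Ch^{1/4}\big\|(V,\sqrt h\,\partial_tV,\sqrt h\,\nabla_\Gamma V)\big\|.
\end{equation}
The second follows by pairing \eqref{L} with $V$ and isolating the term $p^2$.

\step{Step 3: Lifting of the boundary values.}
Let $Z$ denote any of the following operators: $\sqrt h\,\partial_t$, $\sqrt h\,Y_j$, multiplication by a component of $m$, and multiplication by $\vartheta(p/h^{1/4})$. Here $\vartheta$ is smooth, vanishes on $(-\infty,0]$, and $\vartheta(s)=s$ for $s\geq1$. We write $Z^\alpha$ for a product of $|\alpha|$ of them. They preserve admissibility.

Let $\chi_1$ be a cutoff equal to one on $[0,1/2]$ and supported in $[0,1)$. Let $\chi_+$ be a smooth function of $p/h^{1/4}$, equal to $0$ for $p\leq h^{1/4}$ and to $1$ for $p\geq2h^{1/4}$. With $a_0=e^{-t}\chi_0a$, define
\[
V_0=\chi_1(r/\sqrt h)\Big[\chi_+e^{i\zeta rp/h}a_0(t,y+\zeta r\nu)+(1-\chi_+)e^{-rw/h}a_0(t,y)\Big].
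\]
Both exponentials are $O(e^{-crw/h})$ where they are used. Since $w\geq h^{1/4}$, derivatives of $\chi_1$ give negligible terms, and so do those of $\chi_0$. Where $p\geq2h^{1/4}$, the bracket is the continuation of the free solution, so $\LL V_0$ is negligible there. Elsewhere $\vartheta$ is bounded, and every term of \eqref{L} costs at most a factor $Cw^2$, because $r\leq\sqrt h\leq w^2$. Up to negligible terms, therefore,
\begin{equation}\label{source}
|Z^\alpha\LL V_0|\leq C_\alpha w^2e^{-crw/h}h^{-n/4}\langle m\rangle^{-n-1}.
\end{equation}
By \eqref{flux}, this implies $\|Z^\alpha\LL V_0\|_*\leq C_\alpha$. The function
\[
W=\chi_1(r)V_1-e^{-iS/h}\Psi e^{iS/h}V_0
\]
is admissible, and $\LL W+\LL V_0$ is negligible.

\step{Step 4: Commutators.}
Let $\ZZ^k$ be the set of sums of products $Z^\alpha$ with $|\alpha|\leq k$, whose coefficients are independent of $t$ and bounded with all their $\sqrt h\,Y_j$ derivatives. We claim that, for $|\alpha|=k$,
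\begin{equation}\label{comm}
[\LL,Z^\alpha]\in h^{1/2}p\,\ZZ^{k-1}+h^{1/2}r\,\ZZ^{k-1}+h^{3/4}\ZZ^k+h\,(h\partial_r)\ZZ^k+h\sum_j(hY_j)\ZZ^k.
\end{equation}
For $k=1$ this is read from \eqref{L}. The first class comes from $[p^2,\sqrt h\,Y_j]$ and from the identity $(\partial_t+\xi_T\cdot\nabla_\Gamma)m=-h^{-1/2}p\nu$. The second comes from $rB_1$. The power $h^{3/4}$ comes from differentiating $\vartheta(p/h^{1/4})$. The general case follows from Leibniz' rule.

Put $N_k=\sum_{|\alpha|\leq k}\|\LL Z^\alpha W\|_*$, which is finite. By \eqref{energy},
\[
\|Z^\alpha W\|\leq Ch^{-1/3}N_k\quad(|\alpha|\leq k),\qquad \|pZ^\alpha W\|\leq Ch^{-1/12}N_k\quad(|\alpha|\leq k-1).
\]
We estimate the commutators \eqref{comm} in the norm $h^{-1/3}\|\cdot\|$. This gives $N_k\leq C_k+C_kh^{1/12}N_k$. Hence $\|Z^\alpha W\|_e\leq C_\alpha$ for small $h$.

\step{Step 5: Conclusion.}
For $V=Z^\alpha W$ we have
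\[
-h\partial_rV|_{r=0}=\int_0^1(h^2\partial_r^2V-wh\partial_rV)\,e^{-rw/h}\,\frac{dr}h.
\]
By \eqref{L} and \eqref{comm},
\[
|h^2\partial_r^2V|\leq|Z^\alpha\LL W|+C\sum_{|\beta|\leq|\alpha|+2}\big((w^2+r)|Z^\beta W|+h|h\partial_rZ^\beta W|\big).
\]
Also $|Z^\beta W|\leq(r/h)^{1/2}\|h\partial_rZ^\beta W\|_{L^2(dr/h)}$. Using \eqref{source} and $h/w\leq w^2$, we find, up to negligible terms,
\[
w^{-1/2}\big|h\partial_rV|_{r=0}\big|\leq C\sum_{|\beta|\leq|\alpha|+2}\|h\partial_rZ^\beta W\|_{L^2(dr/h)}+Cw^{1/2}h^{-n/4}\langle m\rangle^{-n-1}.
\]
The right-hand side is bounded in $L^2(dt\,d\sigma)$, by Step 4 and \eqref{flux}. Finally,
\[
e^{-t}b=(1-\chi_+)\big(ipa_0+h\partial_\nu a_0+\zeta^{-1}wa_0\big)-\zeta^{-1}h\partial_rW|_{r=0}+O(h^\infty),
\]
and the first term satisfies the required estimates by \eqref{flux}.
\end{proof}

\subsection{Convexity of the action}

An \emph{itinerary} is a sequence $\alpha=(\Theta_1,\dots,\Theta_j)$ of obstacles in $\R^n$, with $j\geq0$ and $\Theta_i\neq\Theta_{i+1}$. For $t\geq\tau$, we consider broken lines on $[0,t]$ with speed in $(1/2,2)$. They have vertices $q_i\in\partial\Theta_i$ at times $\eta/10<s_1<\dots<s_j<t-\eta/10$, and their successive velocities satisfy
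\[
\xi_i=\xi_{i-1}-2p_i\nu(q_i),\qquad p_i=\xi_{i-1}\cdot\nu(q_i)<0.
\]
Other obstacles are ignored. When $j=1$ and $t\leq2\tau$, \emph{we relax the last condition to $p_1<h^{1/6}$}. These extra lines will account for diffraction. Let $R_{\alpha,t}$ be the set of the pairs $(\rho,\rho')=(x,\xi,x',\xi')$ of initial and final points.

In the relaxed case, the map $(q_1,s_1,\xi)\mapsto(x,\xi,\xi')$ is an injective immersion on the compact closure of the region $p_1\leq0$. It is injective because a line enters $\Theta_1$ at one point only. To see that it is an immersion, suppose $dx=d\xi=0$, so that $dq_1=\xi\,ds_1$. If $ds_1\neq0$, then $p_1=0$ and $d\xi'=-2(\xi\cdot d\nu(\xi))\,\nu\,ds_1\neq0$. Consequently
\begin{equation}\label{bilip}
(q_1,s_1,\xi)\mapsto(x,\xi,\xi')\quad\text{is bi-Lipschitz, uniformly for small }h.
\end{equation}
In all cases $R_{\alpha,t}$ is a manifold of dimension $2n$.

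\begin{lemma}\label{lem:convex}
Let $\delta$ denote the difference between two elements of $R_{\alpha,t}$. Then
\begin{equation}\label{convex}
\delta x'\cdot\delta\xi'-\delta x\cdot\delta\xi\geq c\big(|\delta\xi|^2+|\delta\xi'|^2\big)+\frac{c}{(1+t)^3}\big(|\delta x'|-|\delta x|\big)^2-Ch^{1/6}|\delta x|^2,
\end{equation}
with constants independent of $\alpha$ and $t$.
\end{lemma}

\begin{proof}
We use a tilde for the second line and a bar for the mean of the two. Put $(q_0,s_0)=(x,0)$, $(q_{j+1},s_{j+1})=(x',t)$, and $\ell_i=\bar s_{i+1}-\bar s_i\geq c$. Define
\begin{gather*}
X_i^-=\delta q_i-\delta s_i\,\bar\xi_{i-1},\qquad X_i^+=\delta q_i-\delta s_i\,\bar\xi_i,\\
A_i=-2p_i\,\nu(q_i)\cdot(q_i-\tilde q_i),\qquad \tilde A_i=-2\tilde p_i\,\nu(\tilde q_i)\cdot(\tilde q_i-q_i).
\end{gather*}
Then $X_0^+=\delta x$, $X_{j+1}^-=\delta x'$ and $X_{i+1}^-=X_i^++\ell_i\delta\xi_i$. Conservation of speed gives
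\begin{align*}
X_i^+\cdot\delta\xi_i-X_i^-\cdot\delta\xi_{i-1}&=A_i+\tilde A_i,\\
|X_i^+|^2-|X_i^-|^2&=-\delta s_i(A_i-\tilde A_i)+\tfrac14(\delta s_i)^2\big(|\delta\xi_{i-1}|^2-|\delta\xi_i|^2\big).
\end{align*}
By the first identity, the left-hand side of \eqref{convex} equals $\sum\ell_i|\delta\xi_i|^2+\sum(A_i+\tilde A_i)$. By convexity, $A_i$ and $\tilde A_i$ are nonnegative, except in the relaxed case, where they are at least $-Ch^{1/6}|\delta q_1|^2$. In view of \eqref{bilip}, the left-hand side is thus at least $c\mathcal D-Ch^{1/6}|\delta x|^2$, where
\[
\mathcal D=\sum\ell_i|\delta\xi_i|^2+\sum\big(|A_i|+|\tilde A_i|\big).
\]
We have $(|X_i^+|-|X_i^-|)^2\leq\big||X_i^+|^2-|X_i^-|^2\big|$, $|\delta s_i|\leq t$ and $j\leq C(1+t)$. The second identity and the Cauchy--Schwarz inequality then give $(|\delta x'|-|\delta x|)^2\leq C(1+t)^3\mathcal D$.
\end{proof}

By \eqref{convex}, $|\delta\xi|+|\delta\xi'|\leq C(|\delta x|+|\delta x'|)$. So $R=R_{\alpha,t}$ is the graph of a smooth, uniformly Lipschitz map $(\xi_R,\xi'_R)$ over an open set $\mathcal U_R$ of pairs $(x,x')$. We define
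\[
D_R(\rho,\rho')=|\xi-\xi_R(x,x')|+|\xi'-\xi_R'(x,x')|,\qquad K_R=\langle D_R/\sqrt h\rangle^{-2n-2},
\]
with $D_R=\infty$ and $K_R=0$ if $(x,x')\notin\mathcal U_R$. When it is finite, $D_R$ is comparable to the distance from $(\rho,\rho')$ to $R$.

\begin{lemma}\label{lem:chain}
Let $R_i=R_{\alpha_i,t_i}$ for $1\leq i\leq j$, and assume $\sum t_i\leq h^{-1/100}$. For small $h$ and all $\rho_0,\rho_j$,
\[
\int\prod_{i=1}^jK_{R_i}(\rho_{i-1},\rho_i)\,d_h\rho_1\cdots d_h\rho_{j-1}\leq\prod_{i=1}^jC(1+t_i)^{3n}.
\]
\end{lemma}

\begin{proof}
For $0<i<j$ put $e_i=\xi'_{R_i}(x_{i-1},x_i)-\xi_{R_{i+1}}(x_i,x_{i+1})$. We sum \eqref{convex} over $i$, with $\delta x_0=\delta x_j=0$. The negative terms are absorbed by means of $\sum|\delta x_i|^2\leq j^2\sum(|\delta x_i|-|\delta x_{i-1}|)^2$. This yields
\[
\sum_i\delta e_i\cdot\delta x_i\geq c\sum_i(1+t_i)^{-3}\big(|\delta x_i|-|\delta x_{i-1}|\big)^2.
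\]
Hence $(x_i)\mapsto(e_i)$ is injective, and the symmetric part $Q$ of its differential satisfies the same lower bound. The $i$-th pivot in the block Gaussian elimination of $Q$ is the quadratic form
\[
v\mapsto\min\{Q[X]:\ X_i=v,\ X_l=0\text{ for }l>i\}\geq c(1+t_{i+1})^{-3}|v|^2.
\]
Therefore $|\det de|\geq\det Q\geq\prod c(1+t_i)^{-3n}$. The change of variables
\[
(x_i,\xi_i)_i\mapsto(\xi_i-\xi'_{R_i},\ \xi_i-\xi_{R_{i+1}})_i
\]
is then injective and has the same Jacobian. The integrand is at most the product of the factors $\langle\cdot/\sqrt h\rangle^{-n-1}$ over the new variables, and the lemma follows.
\end{proof}

\subsection{Matrix elements of the propagator}

The first estimate holds for short times and for every angle of incidence.

\begin{proposition}\label{prop:short}
Let $t\in\{\tau,2\tau\}$, $\rho\in\mathcal F_\eta$ and $c(\rho,\rho')=\langle U(t)\phi_\rho,\phi_{\rho'}\rangle$. Let $\Theta$ be the obstacle within distance $10\tau$ of $x$, if there is one. There is a set $E_\rho$ on which, uniformly,
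\[
\rho'=\Phi_t\rho+o(1),\qquad \big||\xi'|-|\xi|\big|\leq Ch^{2/5},
\]
with the following properties.
\begin{itemize}
\item[\rm(i)] If $d(\Phi_t\rho)\geq\eta$, then $|c|\leq C(K_{R_{\emptyset,t}}+K_{R_{\Theta,t}})$ on $E_\rho$, and $c(\rho,\cdot)$ is negligible in $L^2$ outside $E_\rho$.
\item[\rm(ii)] In all cases, $c$ is negligible for $\rho'\notin E_\rho$ with $d(x')\geq\eta$ and $1/2\leq|\xi'|\leq2$.
\end{itemize}
\end{proposition}

\begin{proof}
\step{Step 1: Reduction to one obstacle.}
Cut off $\phi_\rho$ to the ball $B(x,\eta/2)$. Since $\|(h^2\Delta+|\xi|^2)^k\phi_\rho\|=O(h^{k/2})$, we may insert a spectral cutoff to $h\sqrt{-\Delta}<3$. We then write $U(t)$ as a superposition of the operators $\cos(s\sqrt{-\Delta})$. By nonstationary phase, the values $|s|>7\tau$ contribute negligibly. By finite speed of propagation, $U(t)\phi_\rho$ is negligible outside $B(x,8\tau)$, and it can be replaced by the function $u(t)$ of Proposition \ref{prop:trace}. If there is no obstacle nearby, the evolution is free and the result is immediate.

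Let $\varrho$ be the minimum of $h^{2/5}$, of $D_{R_{\Theta,t}}$ and, only if the segment $\gamma([0,t])$ misses $\overline\Theta$, of $D_{R_{\emptyset,t}}$. Put $E_\rho=\{\varrho<h^{2/5}\}$. As $h\to0$, the lines of $R_{\Theta,t}$ accumulate only on billiard rays. Continuity of the flow then gives the stated properties of $E_\rho$. We shall prove that
\begin{equation}\label{goal}
|c(\rho,\rho')|\leq C_k\langle\varrho/\sqrt h\rangle^{-k}\quad\text{for all }k,
\end{equation}
when $1/2\leq|\xi'|\leq2$ and either $d(\Phi_t\rho)\geq\eta$ or $d(x')\geq\eta$.

\step{Step 2: Green's formula.}
Let $\phi'=e^{iS'/h}a'$ be the free solution equal to $\phi_{\rho'}$ at time $t$. Its center is $\gamma'(s)=x'-(t-s)\xi'$, and we define $p',w',m'$ accordingly. If $\chi(t)=1$, then, with scalar products taken outside $\Theta$,
\begin{equation}\label{green}
c=\chi(0)\langle u(0),\phi'(0)\rangle+\int_0^t\dot\chi\,\langle u,\phi'\rangle\,ds-\frac i2\int_0^t\!\!\int_\Gamma\chi\,e^{i(S-S')/h}\,b\,\overline{a'}\,d\sigma ds+O(h^\infty).
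\end{equation}
For $(s,y)\in[0,t]\times\Gamma$ put
\[
\mathcal E=|y-\gamma(s)|+|y-\gamma'(s)|+|\xi_T-\xi_T'|+\big||\xi|^2-|\xi'|^2\big|+p_+^2.
\]
A ray with $\gamma(s)\in\Gamma$ and $p\leq0$ is at its first contact with $\Theta$. So, by compactness and our assumptions on $d$, the quantity $|y-\gamma(s)|+|y-\gamma'(s)|+p_+^2$ is bounded below for $s\notin[\eta/4,t-\eta/4]$. The last integrand in \eqref{green} is negligible there, and we may cut it off near $s=0$ and $s=t$.

Suppose that the derivatives $(\sqrt h\,\partial_s)^k\chi$ are bounded. The vector $\theta=h^{-1/2}\nabla_{s,y}(S-S')$ has length comparable to $h^{-1/2}(|\xi_T-\xi'_T|+||\xi|^2-|\xi'|^2|)$, and its $\sqrt h$-derivatives are bounded. Integrating by parts with $\langle\theta\rangle^{-2}(1-i\sqrt h\,\theta\cdot\nabla)$ gains arbitrary powers of $\langle\theta\rangle^{-1}$. Moreover, $|p^2-p'^2|\leq C\sqrt h\,|\theta|$, so that $w^2\leq Cw'^2\langle\theta\rangle$. We apply the Cauchy--Schwarz inequality, Proposition \ref{prop:trace}, and \eqref{flux} for $\gamma'$. The last integral in \eqref{green} is then at most
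\begin{equation}\label{bdry}
C_k\sup_{\chi(s)\neq0,\ y\in\Gamma}\big(1+\mathcal E(s,y)/\sqrt h\big)^{-k}+O(h^\infty).
\end{equation}

\step{Step 3: A geometric fact.}
We claim that there is $C_*\geq1$ such that
\begin{equation}\label{geom}
\mathcal E(s,y)\leq\varepsilon\leq h^{2/5}\quad\text{and}\quad p'(y)\geq-\sqrt\varepsilon\qquad\Longrightarrow\qquad D_{R_{\Theta,t}}\leq C_*\varepsilon.
\end{equation}
Indeed, $|p^2-p'^2|\leq C\varepsilon$, $p\leq\sqrt\varepsilon$ and $p'\geq-\sqrt\varepsilon$. Considering the possible signs, we get
\[
|p+p'|\,(|p|+|p'|)\leq C\varepsilon.
\]
If $|p|+|p'|$ exceeds a small fixed constant, then $|p+p'|\leq C\varepsilon$. The line with velocity $\xi$ reflected at $y$ at time $s$ is then $C\varepsilon$-close to $(\rho,\rho')$.

Otherwise, follow the geodesic $y(\sigma)$ of $\Gamma$ with $y(0)=y$ and initial velocity $\xi_T$. By strong convexity, $(\xi+\xi')\cdot\nu(y(\sigma))$ has derivative at least $c$. It therefore vanishes at a point $q=y(\sigma)$ with $|\sigma|\leq C|p+p'|$. Since $\sigma^2+|\sigma|(|p|+|p'|)\leq C\varepsilon$, we obtain
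\[
|q-\gamma(s+\sigma)|+|q-\gamma'(s+\sigma)|\leq C\varepsilon,\qquad \xi'=\xi-2(\xi\cdot\nu(q))\nu(q)+O(\varepsilon),
\]
and $\xi\cdot\nu(q)\leq C\sqrt\varepsilon\leq Ch^{1/5}$.

In both cases we have found a point of $R_{\Theta,t}$ within $C\varepsilon$ of $(\rho,\rho')$. Its parameters are at distance at least $ch^{1/6}$ from the boundary of their domain. By \eqref{bilip} and \eqref{convex}, the parameters are bi-Lipschitz equivalent to the two end positions. Hence $(x,x')\in\mathcal U_{R_{\Theta,t}}$, and \eqref{geom} follows.

\step{Step 4: Conclusion.}
Fix a large constant $A$ and put $\varepsilon=\varrho/(2AC_*)$. As $|c|\leq1$, we may assume $\varepsilon\geq\sqrt h$. Let $\Sigma=\{\mathcal E\leq\varepsilon\}$.

Suppose first that $\Sigma$ is empty. Then $|\rho'-(x+t\xi,\xi)|\geq c\varepsilon$. Otherwise, either the segment $\gamma([0,t])$ would miss $\overline\Theta$, against the definition of $\varrho$, or its first contact point would belong to $\Sigma$. Thus $|\langle u(0),\phi'(0)\rangle|\leq e^{-c\varepsilon^2/h}+O(h^\infty)$. Now \eqref{green} with $\chi=1$ and \eqref{bdry} give \eqref{goal}.

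Suppose next that $\Sigma$ is not empty, and let $s_*\leq t-\eta/4$ be the largest time occurring in it. By \eqref{geom}, applied with $A\varepsilon$, we have $p'<-\sqrt{A\varepsilon}$ on $\Sigma$. Let $s$ belong to $[s_*+\sqrt\varepsilon,\,s_*+\sqrt\varepsilon+\sqrt h]$. By Taylor's formula, the signed distance from $\gamma'(s)$ to $\Theta$ is at most $(C-\sqrt A)\varepsilon\leq-\varepsilon$. The packet $\phi'(s)$ is then inside the obstacle, and $|\langle u(s),\phi'(s)\rangle|\leq Ce^{-c\varepsilon^2/h}$. We take $\chi$ increasing from $0$ to $1$ on this interval. Since $\mathcal E>\varepsilon$ on its support, \eqref{goal} follows again.

It remains to treat $|\xi'|\notin[1/2,2]$ in case (i). Take $\chi=1$, and recall that $b$ is negligible near $s=0$ and $s=t$. Each integration by parts in $s$ gains a factor $\sqrt h$, so $c$ is negligible for $|\xi'|\leq h^{-k}$. The region $|\xi'|>h^{-k}$ contributes $O(h^{k-1})$ in $L^2$, because $\|u(t)\|_{H^1}\leq C/h$.
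\end{proof}

The second estimate concerns transversal reflections and gives the decay. Let $G$ be a real function in $C_c^\infty(\{d>3\eta\})$, and put $A_z=\Op(e^{zG})$.

\begin{proposition}\label{prop:long}
Let $t=l\tau$ with $l\in\mathbb N$. Let $\mathcal G\subset\mathcal F_\eta$ be a compact set of points whose rays have no tangential contact on $[0,t]$ and satisfy $d(\Phi_t\rho)\geq\eta$. Let $z$ range over a compact set, and put
\[
c(\rho,\rho')=\langle U(\tau)(A_zU(\tau))^{l-1}\phi_\rho,\phi_{\rho'}\rangle,\qquad\rho\in\mathcal G.
\]
Then $c(\rho,\cdot)$ is negligible in $L^2$ outside the ball $|\rho'-\Phi_t\rho|\leq h^{2/5}$. In this ball, for $h\leq h_0$,
\[
|c(\rho,\rho')|\leq C\exp\Big(\operatorname{Re}z\sum_{j=1}^{l-1}G(\Phi_{j\tau}\rho)\Big)J_t(\rho)^{-1/2}K_{R_{\alpha,t}}(\rho,\rho'),
\]
where $\alpha$ is the itinerary of $\rho$. The threshold $h_0$ depends on all the data, but $C$ depends only on $M$ and $\eta$.
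\end{proposition}

\begin{proof}
We use the classical construction of Gaussian beams with transversal reflections \cite{Ra2}. It gives the evolution of a packet, modulo $O(h^\infty)$, as an expansion in powers of $\sqrt h$. The terms are polynomials in the rescaled variable, multiplied by a Gaussian centered on the ray. The complex Lagrangian plane of this Gaussian is transported by $d\Phi_t$.

By Taylor expansion of its symbol, $A_z$ preserves such expansions and multiplies the leading term by the value of $e^{zG}$ at the center. When the center satisfies $d\leq2\eta$, it acts as the identity modulo $O(h^\infty)$. The leading term at time $t$ is therefore $\exp(z\sum G(\Phi_{j\tau}\rho))$ times a normalized Gaussian $g$. The Wigner function of $g$ is that of $\phi_\rho$ transported by $\mathsf S=d\Phi_t(\rho)$. With $X=\rho'-\Phi_t\rho$, integrating the product of the two Wigner functions gives
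\[
|\langle g,\phi_{\rho'}\rangle|^2=2^n\det(I+\mathsf S\mathsf S^T)^{-1/2}\exp\Big(-\frac1h\min_Y\big(|Y|^2+|\mathsf SY-X|^2\big)\Big).
\]
We have $\det(I+\mathsf S\mathsf S^T)^{1/2}\geq J_t(\rho)$. For $|X|\leq h^{2/5}$ and small $h$, the square root of the minimum is at least $cD_{R_{\alpha,t}}$, since $R_{\alpha,t}$ is locally the graph of $\Phi_t$. The remaining terms contribute $O(\sqrt h\,\langle X/\sqrt h\rangle^{-k})$ for every $k$, and they are absorbed when $h\leq h_0$.
\end{proof}

\section{Proof of Theorem \ref{thm:entropy}}\label{sec:entropy}

We construct a weight $G$ whose mean detects a failure of \eqref{entropy}. We then show that the propagator weighted by $e^{zG}$ hardly grows, and we conclude by interpolation in $z$.

\step{Step 1: Setting.}
Write $\Phi=\Phi_\tau$ and $U=U(\tau)$. No ray with speed in $[1/2,2]$ is on the boundary at two times that differ by $\tau$. By compactness, we can fix $\eta>0$ such that, for these speeds,
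\begin{equation}\label{collar}
d(\rho)\leq5\eta\quad\Longrightarrow\quad d(\Phi\rho)>5\eta.
\end{equation}
We call \emph{cells} the translates of a fixed fundamental parallelepiped of the lattice. Lift each ray so that it starts in the basic cell. Record the obstacle that it meets during $[0,\tau)$, if any, and the cell in which it lies at time $\tau$. This defines a finite partition $\mathcal P$ of the phase space. The atom $\mathcal P^l(\rho)$ of $\bigvee_{j<l}\Phi^{-j}\mathcal P$ that contains $\rho$ determines the lifted itinerary on $[0,l\tau)$.

By the Shannon--McMillan--Breiman theorem, $-l^{-1}\log\mu(\mathcal P^l(\rho))$ converges almost everywhere to a $\Phi$-invariant function $H$. It satisfies $0\leq H\leq\log\#\mathcal P$ and $\int H\,d\mu\leq\tau H_{KS}(\mu)$. Given $R\geq1$, put
\[
g=\mathbf 1_{\mathcal S^c}\big(\min(\tau\lambda^+/2,R)-H\big).
\]
Let $C_1\geq1$ be the constant specified in Step 3, which depends only on $M$, $\tau$ and $\eta$. Fix $\beta\geq2\log\#\mathcal P$ such that $16C_1^2e^{-\beta}\leq1$. We shall prove that
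\begin{equation}\label{aim}
\int g\,d\mu\leq\beta\mu(\mathcal S).
\end{equation}
Letting $R\to\infty$ then gives \eqref{entropy} with $C_0=\beta/\tau$.

\step{Step 2: Construction of the weight.}
Fix $0<\epsilon<1$. Let $\mathbb E$ be the conditional expectation on the $\Phi$-invariant sets. By \eqref{collar}, $\mathbb E\mathbf 1_{d>5\eta}\geq1/2$. So the function $F_0=g\mathbf 1_{d>5\eta}/\mathbb E\mathbf 1_{d>5\eta}$ satisfies $\mathbb EF_0=g$ and $-\beta\leq F_0\leq2R$. Choose $F\in C_c^\infty(\{d>4\eta,\ 1/2<|\xi|<2\})$ with the same bounds and with $\|F-F_0\|_{L^1(\mu)}\leq\epsilon^2$. Then $\mathbb EF\leq g+\epsilon$ outside a set of measure $\epsilon$.

For an integer $k$, put $l(\rho)=k$ if $d(\Phi^k\rho)\geq2\eta$, and $l(\rho)=k+1$ otherwise. We use Birkhoff's theorem and the definitions of $H$ and $\lambda^+$. For every large $k$, they provide a compact set $\mathcal G_0\subset\{d\geq3\eta,\ |\xi|=1\}\setminus\mathcal S$ such that
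\[
\mu\big(\{d\geq3\eta\}\setminus(\mathcal S\cup\mathcal G_0)\big)\leq3\epsilon
\]
and, for $\rho\in\mathcal G_0$ and $l=l(\rho)$,
\begin{equation}\label{good}
\exp\Big(\sum_{j=0}^{l-1}F(\Phi^j\rho)\Big)J_{l\tau}(\rho)^{-1/2}\leq e^{4\epsilon l}\mu(\mathcal P^l(\rho)).
\end{equation}
Cover $\mathcal G_0$ by the interiors of finitely many small closed balls centered in $\mathcal G_0$, and let $\mathcal G\subset\mathcal F_\eta$ be the union of these balls. On each ball we use the integer $l$ of its center. We take the balls so small that, on each of them:
\begin{itemize}
\item the itinerary on $[0,l\tau]$ is that of the center, with no tangential contact;
\item $d(\Phi^l\rho)\geq3\eta/2$;
\item the left-hand side of \eqref{good} is at most twice its value at the center.
\end{itemize}

Choose $\psi\in C_c^\infty(\{d>3\eta,\ 1/2<|\xi|<2\};[0,1])$ that vanishes on $\mathcal G_0$ and equals one on $\mathcal F_{4\eta}\setminus\mathcal G$. Define
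\[
G=F-\psi\,(F+\beta),\qquad \mathcal V_z=A_zU=\Op(e^{zG})U.
\]
Then $G\leq F$ everywhere, $G=-\beta$ on $\mathcal F_{4\eta}\setminus\mathcal G$, and $G\leq0$ where $d\leq4\eta$. Since $F_0=0$ on $\mathcal S$, we also have
\begin{equation}\label{meanG}
\int G\,d\mu\geq\int g\,d\mu-\beta\mu(\mathcal S)-2\epsilon^2-3\epsilon(2R+\beta).
\end{equation}

\step{Step 3: Growth of the weighted propagator.}
Let $L=\lceil(3n+1)\epsilon^{-1}\log(1/h)\rceil$. Let $\Pi=\Op(\pi)$, where $\pi\in C_c^\infty(\{d>0,\ 0.9<|\xi|<1.1\};[0,1])$. We claim that, if $k$ is large enough,
\begin{equation}\label{growth}
\|\mathcal V_z^L\Pi\|\leq C'h^{-3n}e^{5\epsilon L}
\end{equation}
for $\operatorname{Re}z=1$ and bounded $\operatorname{Im}z$. The constant $C'$ may depend on everything except $h$.

To each $\rho\in\mathcal F_\eta$ we attach a \emph{move} of $l$ steps, of one of three kinds.
\begin{itemize}
\item If $\rho\in\mathcal G$, the move is \emph{long}, and $l\in\{k,k+1\}$ is as in Step 2.
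\item If $\rho\notin\mathcal G$, we take $l=1$ when $d(\Phi\rho)\geq2\eta$, and $l=2$ otherwise. The move is \emph{penalized} if $d(\rho)\geq4\eta$, and \emph{shallow} if $d(\rho)<4\eta$.
\end{itemize}
When $l=2$, Proposition \ref{prop:short}(ii) shows that $A_zU\phi_\rho=U\phi_\rho+O(h^\infty)$, and $d(\Phi^2\rho)>5\eta$ by \eqref{collar}. In every case, Propositions \ref{prop:short} and \ref{prop:long} give
\begin{equation}\label{move}
\mathcal V_z^l\phi_\rho=\int e^{zG(\rho')}c(\rho,\rho')\phi_{\rho'}\,d_h\rho'+O_{L^2}(h^\infty).
\end{equation}
The integral is over points with $\rho'=\Phi^l\rho+o(1)$, $d(\rho')\geq\eta$ and $||\xi'|-|\xi||\leq Ch^{2/5}$.

We start from $\rho_0\in\mathcal F_\eta$ with $0.8\leq|\xi_0|\leq1.2$, and we iterate \eqref{move} until at most $k+1$ of the $L$ steps remain. The speed changes by $o(1)$ in all, so the points $\rho_0,\rho_1,\dots$ stay in $\mathcal F_\eta$. By \eqref{collar}, two shallow moves are never consecutive. We attach the factor $e^{G(\rho_i)}$ to the move that starts at $\rho_i$.

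The \emph{label} of a move consists of its kind, its length $l$, a relation $R_{\alpha,l\tau}$ occurring in the bound for $c$, and the cell of its end point. Given the starting cell, $e^{G(\rho)}|c(\rho,\rho')|$ is bounded by the sum over the labels of $\theta K_{R_{\alpha,l\tau}}$, with numbers $\theta$ independent of $\rho$ and $\rho'$. Lemma \ref{lem:chain} will multiply each $\theta$ by $C(1+l\tau)^{3n}$. Accordingly, for each of the three kinds, let $\Sigma$ be the sum over its labels of
\begin{equation}\label{factor}
C(1+l\tau)^{3n}\,\theta\,e^{-5\epsilon l}.
\end{equation}
Penalized and shallow moves have boundedly many labels. Hence
\[
\Sigma_{\rm shallow}\leq C_1,\qquad \Sigma_{\rm penalized}\leq C_1e^{-\beta},
\]
with $C_1$ depending only on $M$, $\tau$ and $\eta$. This is the constant announced in Step 1.

For a long move, Proposition \ref{prop:long}, the inequality $G\leq F$ and \eqref{good} give $\theta\leq Ce^{4\epsilon l}\mu(P)$. Here $P$ is an atom of length $l$ that determines $\alpha$ up to a bounded lattice translation. There are at most $Ck^n$ end cells, and the measures of the atoms add up to one. Therefore
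\[
\Sigma_{\rm long}\leq Ck^{4n}e^{-\epsilon k},
\]
with $C$ independent of $k$ and $\mathcal G$. We fix $k$ so that $\Sigma_{\rm long}\leq1/(16C_1)$.

Now divide \eqref{factor} by $4C_1$ for shallow moves, and multiply it by $4C_1$ for the others. The modified factors add up to at most $3/4$. Along any sequence of moves, the shallow ones outnumber the others by at most one. So the sum, over all sequences of $j$ labels, of the products of the factors \eqref{factor} is at most $4C_1(3/4)^j$.

For each sequence of labels we apply Lemma \ref{lem:chain} to the intermediate points. The last point ranges over a bounded set and costs $Ch^{-n}$. The remaining steps cost a constant. Summing over $j$, we obtain
\[
\|\mathcal V_z^L\phi_{\rho_0}\|\leq C'h^{-n}e^{5\epsilon L}.
\]
The errors in \eqref{move} are multiplied at most by $C'h^{-n}e^{C'L}$, which is a fixed power of $1/h$, so they remain negligible.

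Finally, $\Pi u$ is a superposition of packets centered in $\operatorname{supp}\pi$, with coefficients of total mass at most $C'h^{-n}\|u\|$. To each of them we first apply a move of one or two steps, using Proposition \ref{prop:short} with a smaller $\eta$. This brings us to the situation above, at the cost of another factor $C'h^{-n}$. We have proved \eqref{growth}.

\step{Step 4: Interpolation and conclusion.}
Let $u_h$ be the sequence that defines $\mu$, and fix $0<s<1$. Since $\mu$ does not charge the boundary, we can choose $\pi$ such that $\limsup\|u_h-\Pi u_h\|\leq s^2$. The function
\[
f(z)=e^{\epsilon Lz^2}\langle\mathcal V_z^L\Pi u_h,u_h\rangle
\]
is holomorphic, and bounded in the strip $0\leq\operatorname{Re}z\leq1$. On $\operatorname{Re}z=0$ we have $\|\mathcal V_z\|\leq1$, so $|f|\leq1$.

On $\operatorname{Re}z=1$ we have $|f|\leq e^{7\epsilon L}$ for small $h$. This follows from \eqref{growth} and the choice of $L$ when $\epsilon(\operatorname{Im}z)^2\leq\sup|G|$. Otherwise it follows from the trivial bound $\|\mathcal V_z\|\leq e^{\sup|G|}$. The three lines theorem gives
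\begin{equation}\label{three}
|f(s/L)|\leq e^{7\epsilon s}.
\end{equation}

On the other hand, expanding the product gives
\[
\mathcal V_{s/L}^L=U^L+\frac sL\sum_{j=0}^{L-1}U^j\Op(G)U^{L-j}+O(s^2)
\]
in operator norm, with a constant depending only on $\sup|G|$. By \eqref{quasi}, $U^ju_h=e^{-ij\tau/2h}u_h+o(1)$, uniformly for $|j|\leq L$. Hence
\[
\liminf_{h\to0}|f(s/L)|\geq1+s\int G\,d\mu-O(s^2).
\]
We compare this with \eqref{three} and let $s\to0$, which gives $\int G\,d\mu\leq7\epsilon$. Inserting this in \eqref{meanG} and letting $\epsilon\to0$, we obtain \eqref{aim}. \qed

\section{Proofs of Theorems \ref{thm:boundary} and \ref{thm:distributed} and of Corollary \ref{cor}}\label{sec:control}

Let $\mathcal A=-\Delta-q_0+\|q_0\|_\infty$, with Dirichlet conditions. The added constant only multiplies solutions by a phase. By odd reflection and elliptic regularity, $D(\mathcal A)=H^2(\Omega)\cap H^1_0(\Omega)$.

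For Theorem \ref{thm:distributed}, put $X=L^2(\Omega)$ and $\mathcal Bz=z|_\omega$. For Theorem \ref{thm:boundary}, put $X=H_0^1(\Omega)$, with the norm $\|\mathcal A^{1/2}z\|_{L^2}$, and $\mathcal Bz=\partial_\nu z|_{\Gamma_*}$. In both cases
\[
\int_0^T\|\mathcal Be^{-it\mathcal A}z_0\|_{L^2}^2\,dt\leq C\|z_0\|_X^2.
\]
In the boundary case this is the usual multiplier identity \cite{Ma}, with the field $x-x_c$ cut off near the holes, where $x_c$ is the center of the box. By duality \cite{TW}, the systems are well posed, and exact controllability is equivalent to the observability inequality
\begin{equation}\label{obs}
\|z_0\|_X^2\leq C\int_0^T\|\mathcal Be^{-it\mathcal A}z_0\|_{L^2}^2\,dt.
\end{equation}
We derive it through a resolvent estimate, following \cite{BZ}.

\step{Step 1: A stationary estimate.}
For every $\epsilon>0$ there are $C$ and $\lambda_0$ such that
\begin{equation}\label{hautus}
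\|z\|_X^2\leq\epsilon\|(\mathcal A-\lambda)z\|_X^2+C\|\mathcal Bz\|_{L^2}^2\qquad(\lambda\geq\lambda_0).
\end{equation}
Otherwise there are $\lambda=h^{-2}\to\infty$ and $z_h$ with $\|z_h\|_X=1$, $\|(\mathcal A-\lambda)z_h\|_X\leq C$ and $\mathcal Bz_h\to0$. Put $u_h=z_h$ in the distributed case, and $u_h=\mathcal A^{1/2}z_h$ in the boundary case. Then $\|u_h\|_{L^2}=1$ and $(h^2\Delta+1)u_h=O_{L^2}(h^2)$. In the boundary case,
\[
\mathcal A(u_h-h^{-1}z_h)=\mathcal A^{1/2}(\mathcal A^{1/2}+h^{-1})^{-1}(\mathcal A-\lambda)u_h
\]
is bounded in $L^2$. The trace theorem then gives $h\partial_\nu u_h=\partial_\nu z_h+O(h)\to0$ in $L^2(\Gamma_*)$.

The odd extensions of $u_h$ to $M$, once normalized, satisfy \eqref{quasi}. Let $\mu$ be one of their semiclassical measures. By facts (a) and (b) of the introduction, $\mu$ is carried by unobserved rays. Hypothesis (H) now contradicts Theorem \ref{thm:entropy}.

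\step{Step 2: Observability.}
Take $0\neq\chi\in C_c^\infty(0,T;\R)$ and choose $\epsilon$ with $\epsilon\|\chi'\|_{L^2}^2\leq\frac12\|\chi\|_{L^2}^2$. For smooth spectral data, apply \eqref{hautus} to the Fourier transform in time of $\chi(t)e^{-it\mathcal A}z_0$, and integrate over $\lambda\geq\lambda_0$. By the spectral theorem, the frequencies $\lambda<\lambda_0$ contribute at most $C\|\mathcal A^{-1}z_0\|_X^2$. Plancherel's formula and density give, for every $T>0$,
\[
\|z_0\|_X^2\leq C\int_0^T\|\mathcal Be^{-it\mathcal A}z_0\|_{L^2}^2\,dt+C\|\mathcal A^{-1}z_0\|_X^2.
\]
The last term is compact, and we remove it as in \cite{BLR}. The space of data whose observation vanishes on $(0,T)$ has finite dimension. Applying the inequality to difference quotients in time shows that this space is invariant under $\mathcal A$. If it were nontrivial, it would contain an eigenfunction that vanishes in $\omega$, or has zero Cauchy data on $\Gamma_*$. Since $\Omega$ is connected, unique continuation excludes this. A compactness argument then yields \eqref{obs}, and both theorems are proved.

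\step{Step 3: Proof of the corollary.}
A ray of $M$ that touches a reflection hyperplane crosses some such hyperplane transversally. Indeed, a ray contained in one of them meets no obstacle and must cross another. For the control regions of Corollary \ref{cor}, the unobserved rays therefore belong to the copies of $K$. The first of Ikawa's conditions rules out tangential contacts on $K$, and the second gives the entropy inequality. So (H) holds. \qed

\section{Proof of Theorem \ref{thm:counter}}\label{sec:counter}

We build an outer boundary with stable periodic rays that spend almost all their time near $\gamma$. The idea of returning the unstable manifold onto the stable one comes from the example in \cite{CP}.

\step{Step 1: A sequence of fronts.}
The ray $\gamma$ is hyperbolic, and it is the only ray outside $\Omega_1\cup\Omega_2$ that is bounded in both directions of time. Every other ray of its unstable manifold therefore escapes. We can choose one with no tangential contact. Indeed, after a tangency a ray escapes at once, and the unstable front, which is diverging, contains nearby rays that miss the obstacle.

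The rays leaving $\partial\Omega_1$ normally form a diverging front, transverse to the stable manifold of $\gamma$. After $2j$ reflections near $\gamma$, this front converges in $C^\infty$ to the unstable front as $j\to\infty$; this is the inclination lemma (see \cite{Ik,Bu} for billiards). Follow these fronts along the chosen ray, past its last reflection. They are strongly convex, so they have support functions $f_j$ and $f$ on a fixed open subset $O$ of $S^{n-1}$, defined up to constants. We can arrange that $f_j\to f$ in $C^\infty(O)$. After shrinking $O$, we extend $f$ smoothly to the sphere.

Fix $R$ so large that every smooth $g$ with $\|g-f\|_{C^2}\leq1$ gives a support function $R+g$ of a strongly convex domain containing both holes. Choose disjoint balls in $O$, with centers $\sigma_i$, and cutoffs $\chi_i$ supported in them and equal to one near $\sigma_i$. Let $\Omega_0$ be the domain with support function $R+g$, where
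\[
g=f+\sum_{i\geq1}\chi_i\,(f_{j_i}+Q_i-f).
\]
Here $Q_i$ is smooth and vanishes with its differential at $\sigma_i$. We take $j_i\geq i$ so large, and $Q_i$ so small, that the $i$-th term has norm at most $2^{-i}$ in $C^{i+1}$. Then $\Omega_0$ is smooth and strongly convex.

\step{Step 2: Stable periodic rays.}
The ray of the $j_i$-th front with final direction $\sigma_i$ meets $\Gamma_0$ normally. It also meets $\partial\Omega_1$ normally at its other end, so it is a periodic ray $\gamma_i$. Its length tends to infinity, while the time that it spends outside any fixed neighborhood of $\gamma$ remains bounded.

If $Q_i=0$, then $\Gamma_0$ coincides with the front near the point of impact, and all the nearby normal rays are periodic. The linearized return map on $T^*\Gamma_0$ is symplectic and fixes the zero section pointwise. It is thus $\left(\begin{smallmatrix}I&B\\0&I\end{smallmatrix}\right)$ with $B$ symmetric. The matrix $B$ is invertible, because reflections on convex obstacles create no conjugate points.

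Varying the Hessian of $Q_i$ changes the second fundamental form at that point by an arbitrary small symmetric matrix, and does not move $\gamma_i$. The return map becomes conjugate to
\[
\begin{pmatrix}I&0\\-E&I\end{pmatrix}\begin{pmatrix}I&B\\0&I\end{pmatrix},
\]
where $E$ is an arbitrary small symmetric matrix. Take $E$ diagonal in an eigenbasis of $B$, with $EB=\operatorname{diag}(2-2\cos\theta_l)$. The eigenvalues of the return map are then $e^{\pm i\theta_l}$, $1\leq l\leq n-1$. We choose the $\theta_l$ small and such that $\theta_1,\dots,\theta_{n-1},\pi$ are rationally independent.

\step{Step 3: Failure of observability.}
We use the classical construction of quasimodes on a periodic ray with transversal reflections and such a return map \cite{Ra1,Po}. Along a sequence $h\to0$, it gives normalized functions $u_h\in H^2\cap H_0^1(\Omega)$ with $(h^2\Delta+1)u_h=O(h^\infty)$, whose semiclassical measure is the uniform probability measure on $\gamma_i$.

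We may project $u_h$ on the spectral window $|h^2\lambda-1|\leq h^4$, which changes it negligibly in $H^2$. Then $e^{it\Delta}u_h-e^{-it/h^2}u_h$ is $o(1)$ in $L^2$ and bounded in $H^2$, uniformly on $[0,T]$. Moreover, $\|h\nabla u_h\|_{L^2}\to1$. Rellich's identity, with a field supported near $\Gamma_0$, bounds $\|h\partial_\nu u_h\|_{L^2(\Gamma_0)}^2$ by the mass of $(u_h,h\nabla u_h)$ near $\Gamma_0$, up to $o(1)$. Hence
\[
\limsup_{h\to0}\int_0^T\Big(\|h\partial_\nu e^{it\Delta}u_h\|_{L^2(\Gamma_0)}^2+\|e^{it\Delta}u_h\|_{L^2(\omega)}^2\Big)dt\leq\frac{CT}{\operatorname{length}(\gamma_i)},
\]
with $C$ independent of $i$. Letting $i\to\infty$ shows that \eqref{obs} fails for both observations and for every $T$. \qed

\end{document}
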